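\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[authoryear,round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\T}{\mathcal T}
\newcommand{\Po}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\Le}{L^{\mathrm e}_\alpha}
\newcommand{\Lf}{L^{\mathrm f}_\alpha}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\diam}{diam}
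\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}

\title{On shortest confidence intervals for directionally\\ pathwise differentiable functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how short a uniformly valid confidence interval can be for a directionally pathwise differentiable functional. For every directional derivative, the optimal fixed length and the optimal worst-case expected length are both equal, up to universal constants, to a modulus of continuity in a Gaussian-smoothed Wasserstein distance. For piecewise smooth functions of finitely many regular parameters, uniformly valid intervals attain the exact optimal lengths without knowledge of the ties. We evaluate the bound for the two main classes of targets. For the largest of any number of means, with any covariance matrix, it has the order of the expected largest estimation error. Thus no correlation structure permits more than a constant-factor worst-case improvement on the plug-in maximum. For conditional maxima it is an explicit series. In a randomized trial, root-$n$ uniform inference on the optimal treatment value is possible if and only if the covariate is discrete and its ordered probabilities satisfy $\sum_k\sqrt{p_k/\log(ek)}<\infty$.
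\end{abstract}

\section{Introduction}\label{sec:intro}

For a pathwise differentiable parameter, one number governs first-order inference. The norm of the canonical gradient determines both the local minimax risk and the length of the shortest uniformly valid confidence interval \citep{vdV1998}. Parameters defined by maxima, rankings or absolute values have derivatives that are nonlinear in the score at a tie, and they admit no regular estimator there \citep{HiranoPorter2012}.

\citet{Xu2026} obtains a convolution theorem for such parameters by requiring regularity only along a subspace or cone of scores. The associated Wald intervals can lose coverage in the other directions. That paper closes by asking how short an interval can be when coverage must hold uniformly over unknown ties and near ties, and how to construct it. It asks for an answer that distinguishes fixed from expected length, and unrestricted from equivariant intervals. We answer these questions and compute the resulting bounds.

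Consider $K$ programmes with values $\mu\in\R^K$, and suppose that we observe
\begin{equation}\label{eq:intro}
X=\mu+\xi,\qquad \xi\sim N(0,\Sigma).
\end{equation}
The target is $\max_a\mu_a$. A simultaneous confidence band gives an interval with length of order $w=\E\max_a\abs{\xi_a}$. When $\Sigma=I_K$, this order is $\sqrt{\log K}$, and it cannot be improved because one programme can exceed the others by that order without being detected. By contrast, the convolution bound at a full tie is the variance $1/K$.

For general $\Sigma$, it is much less clear that estimating one number should cost as much as estimating the whole vector. Programmes may be correlated at many scales, and an argument that hides one programme among well-separated competitors sees only one scale. Moreover, closely related maxima can be estimated far better than the plug-in suggests. The Euclidean norm of a $d$-dimensional standard Gaussian mean is a maximum of linear functionals with $w\asymp d^{1/2}$, yet it can be estimated with error of order $d^{1/4}$ \citep[see][]{Kania2025}.

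Our general result explains what separates these cases. Let $\gamma$ be the directional derivative. Let $\omega_\gamma(t)$ be the largest difference between the means of $\gamma$ under two priors whose Gaussian mixtures are within Wasserstein distance $t$. We prove that the shortest interval of level $1-\alpha$ has length of order
\[
\omega_\gamma\bigl(\sqrt{\log(1/\alpha)}\bigr).
\]
The constants do not depend on $\gamma$, on the dimension, or on $\alpha\le1/4$. No convexity or additivity is assumed. The formula applies to fixed length and to worst-case expected length, and $\omega_\gamma(1)$ is the order of the minimax root mean squared error.

Our second main result solves problem \eqref{eq:intro} up to universal constants. For every covariance matrix, the optimal length has order
\[
\E\max_a\abs{\xi_a}+\max_a\Sigma_{aa}^{1/2}\sqrt{\log(1/\alpha)},
\]
and the minimax error has order $\E\max_a\abs{\xi_a}$. The lower bound uses a random set of tied programmes, built along a majorizing-measure tree. The set has little Gaussian width, but the best programme can be placed in it without the data revealing that this was done.

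We also evaluate the modulus for conditional maxima, which include optimal treatment values, instrumental-variable bounds and calibration error. Here the plug-in rate can be improved, and we find the exact condition under which the length bound is finite. An explicit interval attains its order in a randomized trial with countably many strata.

The general theorem builds on the theory of linear functionals over convex parameter sets \citep{DonohoLiu1991,Donoho1994,Low1997,ArmstrongKolesar2018}. Deriving an estimator by dualizing a testing bound is the method of \citet{JuditskyNemirovski2009} and \citet{PolyanskiyWu2019}. The latter use a $\chi^2$ modulus between mixtures to characterize the risk for affine functionals of a mixing law and for separable functionals. Their estimators are averages over independent coordinates. We dualize over Lipschitz estimators, which removes the need for separability, and the main work is to show that the resulting Wasserstein quantity is a lower bound. The smoothed Wasserstein distance itself is studied by \citet{Goldfeld2020}.

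Estimation of the largest normal mean goes back to \citet{BlumenthalCohen1968}. \citet{Song2014} and \citet{Takatsu2024} give local minimax bounds for nondifferentiable targets, while \citet{CLR2013} and \citet{FangSantos2019} develop inference procedures. \citet{KoltchinskiiZhilova2021}, following \citet{Nemirovski2000}, bound the risk of the least favorable functional in a smoothness class from below under isotropic noise. \citet{YangYuan2026} show that Gaussian width is the order of the minimax regret for choosing a maximizer. We know of no earlier lower bound of this order for estimating the maximum itself under arbitrary covariance. The logarithmic gain for conditional maxima comes from the approximation and duality mechanism of \citet{LNS1999}, \citet{CaiLow2011} and \citet{JHW2018}, which we apply to strata of unequal size.

Section~\ref{sec:setting} defines the length bounds and establishes their attainment. Section~\ref{sec:modulus} characterizes them for a general derivative, and Section~\ref{sec:max} treats maxima. Section~\ref{sec:applications} contains the applications, and Section~\ref{sec:discussion} discusses what remains open. Proofs are in the appendices.

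\section{Statistical model, coverage, and the length bounds}\label{sec:setting}

We use the framework of \citet[Section 2]{Xu2026}. Throughout, $0<\alpha\le1/4$ and $t_\alpha=\sqrt{\log(1/\alpha)}$, so that $t_\alpha>1$. The letters $c,C$ denote positive universal constants, and $\asymp$ denotes equality up to such constants. Subscripts indicate any further dependence. Intervals are closed and may be randomized, and $\abs I$ is the length of $I$.

\subsection{Directional derivatives and the limit experiment}

We observe $n$ independent draws from a law in a model $\Po$. Fix $P\in\Po$. For a path $t\mapsto P_{t,h}$ in $\Po$ that is differentiable in quadratic mean (DQM) at $P$ with score $h$, write $P_{n,h}$ for its value at $t=n^{-1/2}$.

\begin{assumption}\label{ass:paths}
$\T$ is a closed linear subspace of $L_2^0(P)$ whose elements are all scores of DQM paths in $\Po$. There is a continuous, positively homogeneous $\gamma:\T\to\R$ such that $t^{-1}\{\Psi(P_{t,h})-\Psi(P)\}\to\gamma(h)$ as $t\downarrow0$, along each DQM path with score $h\in\T$.
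\end{assumption}

For a finite-dimensional subspace $V\subseteq\T$, the limit experiment consists of observing $Y=h+Z$, where $h\in V$ and $Z$ is standard Gaussian in $V$. An interval $I(Y)$ is \emph{valid on $V$} if $P_h\{\gamma(h)\in I(Y)\}\ge1-\alpha$ for all $h\in V$.

\begin{definition}\label{def:bounds}
The expected-length, fixed-length and risk bounds are
\begin{gather*}
\Le(\gamma)=\sup_V\inf_I\sup_{h\in V}\E_h\abs I,\qquad
\Lf(\gamma)=\sup_V\inf\{\ell:\abs I\le\ell\text{ for some }I\},\\
R(\gamma)=\sup_V\inf_T\sup_{h\in V}\bigl[\E_h\{T(Y)-\gamma(h)\}^2\bigr]^{1/2},
\end{gather*}
where $V$ ranges over finite-dimensional subspaces of $\T$ and $I$ over intervals valid on $V$.
\end{definition}

A sequence of intervals $I_n$ is \emph{uniformly valid} if $\liminf_n\inf_{Q\in\Po}Q^n\{\Psi(Q)\in I_n\}\ge1-\alpha$. It is \emph{locally valid at $P$} if $\liminf_nP^n_{n,h}\{\Psi(P_{n,h})\in I_n\}\ge1-\alpha$ along each path with score in $\T$. Uniform validity implies local validity. As is usual in local minimax theory, we measure expected length after truncation:
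\[
\mathcal L_P(I_n)=\sup_{h}\ \sup_{M<\infty}\ \limsup_n\ \E_{P^n_{n,h}}\min\{M,\sqrt n\,\abs{I_n}\}.
\]
The first supremum is over all scores in $\T$ and their paths.

\subsection{The lower bound and its exact attainment}

The lower bound needs only Assumption~\ref{ass:paths}. For attainment we consider targets that depend on finitely many regular parameters.

\begin{assumption}\label{ass:composite}
$\Psi=g\circ\mu$ with $\mu:\Po\to\R^K$ and $g$ continuous, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item For each $\theta\in\mu(\Po)$ there is a continuous, positively homogeneous $g'_\theta$ such that $g(\theta+u)=g(\theta)+g'_\theta(u)+O(\norm u^2)$ as $u\to0$. No uniformity in $\theta$ is required.
\item There are matrices $\Sigma(Q)$ with eigenvalues in a fixed compact subset of $(0,\infty)$, estimators $\hat\mu_n,\hat\Sigma_n$, and positive numbers $d_n\to0$ with the following properties. For each $Q\in\Po$, the law of $\sqrt n\{\hat\mu_n-\mu(Q)\}$ is within bounded-Lipschitz distance $d_n$ of $N(0,\Sigma(Q))$. Also $\hat\Sigma_n-\Sigma(Q)\to0$ in probability, uniformly in $Q$.
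\end{enumerate}
\end{assumption}

Condition (a) holds for finite compositions of twice continuously differentiable maps, maxima, minima and order statistics. Condition (b) holds for means of bounded variables with uniformly nonsingular covariance. We call $\hat\mu_n$ \emph{efficient at $P$} if $\mu$ is pathwise differentiable there, with gradients in $\T$ whose Gram matrix is $\Sigma(P)$.

\begin{theorem}[length bounds]\label{thm:transfer}
\begin{enumerate}[label=(\arabic*)]
\item Under Assumption~\ref{ass:paths}, let $I_n$ be locally valid at $P$. Then $\mathcal L_P(I_n)\ge\Le(\gamma)$. If $\sqrt n\abs{I_n}\le\ell+o_{P^n}(1)$, then $\ell\ge\Lf(\gamma)$. Both statements also hold along any subsequence.
\item Under Assumption~\ref{ass:composite}, there are uniformly valid sequences $I_n^{\mathrm e}$ and $I_n^{\mathrm f}$ such that
\[
\mathcal L_P(I_n^{\mathrm e})=\Le(\gamma),\qquad \sqrt n\,\abs{I_n^{\mathrm f}}\le\Lf(\gamma)+o_{P^n}(1)
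\]
simultaneously at every $P$ where Assumption~\ref{ass:paths} holds and $\hat\mu_n$ is efficient. Here $\gamma$ is the derivative at $P$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:transfer} identifies $\Le$ and $\Lf$ as the efficiency bounds for uniform inference. One procedure attains the bound at each law, with its exact constant, although the pattern of ties is unknown. The proof follows Le Cam's method: a pilot sample localizes the problem, and an optimal Gaussian rule is applied to the remaining data. The rest of the paper determines how large these bounds are.

\section{A modulus for general directional derivatives}\label{sec:modulus}

By a prior we mean a law with finite first moment on a finite-dimensional subspace of $\T$. For priors $\pi,\pi'$ on a common subspace $V$, put
\[
W(\pi,\pi')=W_1(\pi*N_V,\ \pi'*N_V),
\]
where $N_V$ is the standard Gaussian law on $V$ and $W_1$ is the smallest expected distance over couplings. Enlarging $V$ does not change $W$, since one can append common noise to a coupling or project it back.

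\begin{definition}\label{def:modulus}
The \emph{modulus} of $\gamma$ is
\[
\omega_\gamma(t)=\sup\Bigl\{\int\gamma\,d\pi-\int\gamma\,d\pi':\ W(\pi,\pi')\le t\Bigr\},\qquad t>0.
\]
\end{definition}

For a linear derivative $\gamma=\ip\lambda\cdot$, the modulus is $t\norm\lambda$. In general, point masses show that $\gamma$ is Lipschitz with constant at most $\omega_\gamma(t)/t$. By Kantorovich--Rubinstein duality, replacing $\pi$ by $s\pi+(1-s)\pi'$ multiplies both $W$ and the difference of means by $s$. Hence
\begin{equation}\label{eq:mixing}
\int\gamma\,d(\pi-\pi')\le\omega_\gamma(t)\Bigl\{1+\frac{W(\pi,\pi')}t\Bigr\}
\end{equation}
for all priors, and $\omega_\gamma(1)\le\omega_\gamma(t)\le t\,\omega_\gamma(1)$ for $t\ge1$.

\begin{theorem}[characterization of optimal length and risk]\label{thm:modulus}
Let $\gamma:\T\to\R$ be continuous and positively homogeneous.
\begin{enumerate}[label=(\arabic*)]
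\item With a universal $c>0$, and with infinite values allowed,
\[
c\,\omega_\gamma(t_\alpha)\le\Le(\gamma)\le\Lf(\gamma)\le5\,\omega_\gamma(t_\alpha),\qquad
c\,\omega_\gamma(1)\le R(\gamma)\le2\,\omega_\gamma(1).
\]
\item If $\omega_\gamma(t)<\infty$, then on each finite-dimensional $V$ there is an estimator $T$ with Lipschitz constant at most $\omega_\gamma(t)/t$ and $\sup_{h\in V}\abs{\E_hT(Y)-\gamma(h)}\le\omega_\gamma(t)/2$. These estimators yield the upper bounds in (1).
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:modulus} shows that $\omega_\gamma$ takes the place of the norm of the canonical gradient. Together with Theorem~\ref{thm:transfer}, it rules out uniformly valid intervals with worst-case expected length $O(n^{-1/2})$ whenever $\omega_\gamma(1)=\infty$ at some law. It also shows that variable length improves on fixed length by at most a universal factor in the worst case. The two mixtures in the definition need not be close in total variation. Requiring only that they be close in Wasserstein distance simplifies the calculations below.

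\begin{remark}[equivariance]\label{rem:equivariance}
Suppose $V$ is an orthogonal sum $V_1\oplus V_2$ and $\gamma(h+u)=\gamma(h)+\gamma(u)$ for all $h\in V$ and $u\in V_1$. Apply part (2) on $V_2$ with $t=t_\alpha$, and add $\gamma(Y_1)$, where $Y_1$ is the projection of $Y$ on $V_1$. The resulting estimator is equivariant under shifts in $V_1$. It has the same bias bound and Lipschitz constant at most $\sqrt2\,\omega_\gamma(t_\alpha)/t_\alpha$. Equivariance therefore also costs at most a universal factor.
\end{remark}

\section{Maxima of smooth parameters}\label{sec:max}

Suppose the target is the largest of $K$ pathwise differentiable parameters, with gradients $\lambda_1,\dots,\lambda_K\in\T$ and Gram matrix $\Sigma$. When the parameters tied for the maximum are those in $S\subseteq[K]=\{1,\dots,K\}$, the derivative is $\gamma_S(h)=\max_{a\in S}\ip{\lambda_a}h$. With $\xi\sim N(0,\Sigma)$, put
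\[
w=\E\max_a\abs{\xi_a},\qquad \sigma=\max_a\norm{\lambda_a}.
\]

\begin{theorem}[maxima under arbitrary covariance]\label{thm:max}
Let $L_\alpha$ denote either $\Le$ or $\Lf$. The following hold with universal constants.
\begin{enumerate}[label=(\arabic*)]
\item $\max_{S\ne\emptyset}L_\alpha(\gamma_S)\asymp w+\sigma t_\alpha$ and $\max_{S\ne\emptyset}R(\gamma_S)\asymp w$.
\item If the gradients are affinely independent, in particular if $\Sigma$ is nonsingular, then
\[
L_\alpha(\gamma_{[K]})\asymp w+\sigma t_\alpha,\qquad R(\gamma_{[K]})\asymp w.
\]
\item In experiment \eqref{eq:intro}, let $\Sigma$ be any positive semidefinite matrix and let the parameter set be $\{\mu\in\R^K:\norm\mu_\infty\le r\}$, with $0<r\le\infty$. The optimal fixed length and the optimal worst-case expected length for $\max_a\mu_a$ both have order $\min\{r,\,w+\sigma t_\alpha\}$. The minimax root mean squared error has order $\min\{r,w\}$.
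\end{enumerate}
\end{theorem}

Theorem~\ref{thm:max} shows that estimating the largest mean is as hard as estimating all the means in the maximum norm, for each covariance matrix separately. No bias correction can reduce the worst-case error of the plug-in maximum by more than a universal factor. Projecting a simultaneous band is optimal in the same sense. Part (3) covers near ties: knowing that all values lie in a range of order $r$ changes the order of the bound only when $r$ falls below $w+\sigma t_\alpha$. Part (2) applies to the best-programme value of \citet[Section 6.6]{Xu2026} whenever the Gram matrix of the tied programmes is nonsingular.

The lower bounds rest on the following construction. Let $G$ be standard Gaussian in the span of the gradients. Write $w_0(S)=\E\gamma_S(G)$ for a fixed set $S$, and $w_0=w_0([K])$.

\begin{lemma}[hiding the maximizer]\label{lem:hide}
There are universal constants $\rho\in(0,1)$ and $C_1$ with the following property. One can couple $G$ with a random nonempty set $S\subseteq[K]$ so that:
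\begin{enumerate}[label=(\alph*)]
\item $\gamma_S(G)=\gamma_{[K]}(G)$ almost surely;
\item every value of $S$ satisfies $w_0(S)\le w_0/2+C_1\sigma$;
\item if $G'$ is an independent standard Gaussian vector and $0<b\le\rho$, then
\[
\E\,\chi^2\bigl(\Law(bG+G'\mid S)\,\big\|\,\Law(bG+G')\bigr)\le1/100.
\]
\end{enumerate}
\end{lemma}

Lemma~\ref{lem:hide} gives two explanations of the same data. If the local parameter $bG$ is coupled with the tied set, the target has mean $bw_0$. If it is drawn independently of the tied set, the target has mean at most $b(w_0/2+C_1\sigma)$. By (c), an observer who knows $S$ cannot tell which occurred.

\section{Applications}\label{sec:applications}

\subsection{Optimal values over a class of decisions}

Let $\mathcal F$ be a countable class of measurable payoff functions bounded by one in absolute value, and let $\Po$ contain all laws. Given known costs $\kappa\in[-2,2]^{\mathcal F}$, the optimal value is $\Psi_\kappa(Q)=\sup_{f\in\mathcal F}(Qf-\kappa_f)$. Let $\mathbb G_Q$ be the centered Gaussian process with covariance $\Cov_Q(f,f')$, and put $w^*=\sup_Q\E\sup_{f\in\mathcal F}\abs{\mathbb G_Qf}$. Write $\mathbb P_n$ for the empirical law.

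\begin{corollary}[optimal values]\label{cor:class}
For all $\kappa$, $n$ and $Q$, the interval $\Psi_\kappa(\mathbb P_n)\pm Cw^*t_\alpha/\sqrt n$ has coverage at least $1-\alpha$. Conversely, for each $u<w^*$ there are costs $\kappa$ and a law $P$ such that every uniformly valid sequence of intervals for $\Psi_\kappa$ has $\mathcal L_P(I_n)\ge cu$.
\end{corollary}

The first assertion is a standard symmetrization bound \citep[cf.][]{GineZinn1991}. The converse shows that its complexity condition is necessary for every procedure. Root-$n$ inference on the optimal value, with a constant that does not depend on the costs, is possible exactly when $w^*<\infty$.

\subsection{Conditional maxima}

Now let $\Psi(Q)=\E_Q\max_{j\le J}b_j(Q,X)$, where $X$ takes values in a standard Borel space. Let $\mathcal J^*(x)$ be the set of maximizing branches at $P$, and let $j_0(x)$ be its smallest element. Under the path conditions of \citet[Section 6.1]{Xu2026}, the derivative on $\T=L_2^0(P)$ is
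\begin{equation}\label{eq:cm}
\gamma(h)=\ip{\lambda_0}h+\E\max_{j\in\mathcal J^*(X)}\E[(r_j-r_{j_0(X)})h\mid X].
\end{equation}
Here $\lambda_0\in L_2^0(P)$ is the gradient obtained by holding the selection $j_0$ fixed, and the branch residuals $r_j\in L_2(P)$ have conditional mean zero given $X$. That paper verifies these conditions for treatment values, Balke--Pearl bounds and calibration error. Define
\[
v(x)=\max_{j,j'\in\mathcal J^*(x)}\E[(r_j-r_{j'})^2\mid X=x],
\]
which is zero wherever there is no tie.

\begin{theorem}[conditional maxima]\label{thm:cm}
Let $\gamma$ have the form \eqref{eq:cm}.
\begin{enumerate}[label=(\arabic*)]
\item If the finite measure $v\,dP_X$ is not purely atomic, then $\Le(\gamma)=\Lf(\gamma)=R(\gamma)=\infty$.
\item Otherwise let $a_1^2\ge a_2^2\ge\cdots$ be the masses of its atoms, with $a_k\ge0$. Then
\[
\omega_\gamma(1)\asymp_J\norm{\lambda_0}+\sum_k\frac{a_k}{\sqrt{\log(ek)}}.
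\]
The same expression gives the order of $R(\gamma)$ and, with constants also depending on $\alpha$, of $\Le(\gamma)$ and $\Lf(\gamma)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:cm} shows that the length bound can be infinite although the convolution variance is finite. Part (1) is the local counterpart of the slow rates for $L_1$ norms in \citet{LNS1999}. It implies that the pointwise root-$n$ Wald intervals of \citet{LvdL2016} cannot be made locally valid at such laws by any fixed enlargement.

Part (2) locates the boundary between finite and infinite bounds. It also shows that Theorem~\ref{thm:max}(2) needs a condition on the gradients. With $d$ equally likely tied strata and $v\equiv1$, the series has order $\sqrt{d/\log d}$. The derivative is then a maximum over exponentially many affinely dependent gradients, for which $w$ has order at least $\sqrt d$.

\subsection{The optimal treatment value in a randomized trial}

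Fix a known covariate law $P_X$. Treatment $A\in\{0,1\}$ is assigned by a fair coin, and the outcome $Y\in[-1,1]$ has an arbitrary conditional law given $(X,A)$. The target is $\Psi=\E\max_a\E[Y\mid X,A=a]$. Let $\ell_n$ be the infimum of the worst-case expected length over intervals with coverage at least $1-\alpha$ at every law in this model. If $P_X$ is purely atomic with masses $p_1\ge p_2\ge\cdots$, put
\[
H(P_X)=\sum_k\sqrt{\frac{p_k}{\log(ek)}},
\]
and otherwise put $H(P_X)=\infty$.

\begin{corollary}[root-$n$ inference on the optimal value]\label{cor:trial}
In this model,
\[
c\,H(P_X)\le\liminf_n\sqrt n\,\ell_n\le\sup_n\sqrt n\,\ell_n\le C\alpha^{-1/2}H(P_X).
\]
In particular, $\ell_n=O(n^{-1/2})$ if and only if $H(P_X)<\infty$.
\end{corollary}

The attaining interval is explicit. Put $m=n/2$ and $D=2(2A-1)Y$, and draw an independent Poisson variable $n_0$ with mean $m$. If $n_0>n$, report $[-1,1]$. Otherwise, for the atom $x_k$ of mass $p_k$, set
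\begin{equation}\label{eq:estimator}
\begin{gathered}
\Pi_k(u)=\prod_{i\le n_0:\,X_i=x_k}\Bigl(1+\frac{\ii uD_i}m\Bigr),\qquad
\Lambda_k^2=\frac{m\log(ek)}{8p_k},\\
T_k=\frac2\pi\int_0^{\Lambda_k}\frac{1-\re\Pi_k(u)}{u^2}\,du,\qquad
\hat\Psi=\mathbb P_nY+\frac12\sum_kT_k,
\end{gathered}
\end{equation}
and report $\hat\Psi\pm CH(P_X)/\sqrt{n\alpha}$. Each integrand is a polynomial, and unobserved strata contribute zero.

At a complete tie with unit outcome variance, the bias of the plug-in in the limit experiment is proportional to $\sum_k\sqrt{p_k}$. Corollary~\ref{cor:trial} shows that root-$n$ inference can remain possible when this bias is infinite. An example is $p_k\propto k^{-2}\{\log(ek)\}^{-3/2}$.

\section{Discussion}\label{sec:discussion}

The convolution bounds of \citet{Xu2026} depend on the derivative where it is linear. Uniform inference depends on the whole derivative, and Theorem~\ref{thm:modulus} shows that it does so, up to constants, through one modulus. For a maximum of freely varying parameters, this modulus has the order of the Gaussian width. For a conditional maximum, the additive structure across strata gives a logarithmic gain and no more.

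Three limitations should be noted. First, Theorem~\ref{thm:transfer} attains the exact optimal constants but describes them only as values of Gaussian decision problems, and we do not study how to compute the optimal rules. Our closed-form evaluations hold up to constant factors. Second, for infinite-dimensional targets we construct attaining intervals only in the models of Corollaries~\ref{cor:class} and~\ref{cor:trial}. The latter uses the covariate law and the assignment probabilities. Third, the criteria are worst-case over local alternatives. The shortest expected length at one specified local parameter is a different quantity.

\appendix

\section{Proofs of the general results}\label{app:general}

\subsection{Gaussian tools}

Let $Z$ be standard Gaussian in a Euclidean space, with law $N$. We use the following published results.
\begin{enumerate}[label=(G\arabic*)]
\item \emph{Concentration} \citep{Ledoux2001}. If $f$ is $1$-Lipschitz, then $\Var f(Z)\le1$ and $P\{f(Z)>\E f(Z)+u\}\le e^{-u^2/2}$ for $u\ge0$.
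\item \emph{Hypercontractivity} \citep{Nelson1973}. Let $U_sf(z)=\E f(sz+\sqrt{1-s^2}Z)$ for $0\le s\le1$. If $1<p\le q$ and $s^2(q-1)\le p-1$, then $\norm{U_sf}_{L_q(N)}\le\norm f_{L_p(N)}$.
\item \emph{Transportation} \citep{Talagrand1996}. For any law $Q$, $W_1(Q,N)^2\le2\,\mathrm{KL}(Q\|N)\le2\chi^2(Q\|N)$.
\item \emph{Majorizing measures} \citep[Theorem 2.4.1]{Talagrand2014}. Given vectors $\lambda_1,\dots,\lambda_K$, there are successively finer partitions $\mathcal A_k$ of $[K]$, with $\mathcal A_0=\{[K]\}$ and $\abs{\mathcal A_k}\le2^{2^k}$, such that
\[
\max_a\sum_{k\ge0}2^{k/2}\diam A_k(a)\le C_0\,\E\max_a\ip{\lambda_a}Z.
\]
Here $A_k(a)$ is the cell containing $a$, diameters refer to $\norm{\lambda_a-\lambda_b}$, and $C_0$ is universal. We may take $\mathcal A_k$ to consist of singletons for all $k\ge1$ with $2^{2^k}\ge K$.
\end{enumerate}
We write $z_p$ for the $p$-quantile of $N(0,1)$. The Neyman--Pearson lemma gives one further fact.
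\begin{enumerate}[label=(G5)]
\item Let $\beta<1/2$. A possibly randomized event with probability at most $\beta$ under $N(x',I)$ has probability at most $1/2$ under $N(x,I)$ whenever $\norm{x-x'}\le z_{1-\beta}$.
\end{enumerate}

\subsection{The length bounds}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
\emph{Step 1: the lower bound.}
Fix $V$ with orthonormal basis $(e_i)$, and let $\Delta_n=\sum_i(\sqrt n\,\mathbb P_ne_i)e_i$. Let $A_n\le B_n$ be the endpoints of $\sqrt n\{I_n-\Psi(P)\}$, viewed in the compact space $[-\infty,\infty]$. Any subsequence has a further subsequence along which $(A_n,B_n,\Delta_n)$ converges in law under $P^n$ to some $(A,B,Z)$. The conditional law of $(A,B)$ given $Z$ defines a randomized interval $I$. By local asymptotic normality and Le Cam's third lemma \citep[Lemma 25.14 and Theorem 6.6]{vdV1998}, the limit of $(A_n,B_n)$ under $P^n_{n,h}$ is the pair of endpoints of $I(h+Z)$, for every $h\in V$.

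The set $\{(a,b,x):a\le x\le b\}$ is closed, and $\sqrt n\{\Psi(P_{n,h})-\Psi(P)\}\to\gamma(h)$. Hence $I$ is valid on $V$ by the portmanteau theorem. Length is lower semicontinuous if we set it to zero when $a=b=\pm\infty$, and those two outputs can be replaced by $\{0\}$. Therefore $\E_h\min(M,\abs I)\le\mathcal L_P(I_n)$ for all $h\in V$ and $M$. Letting $M\to\infty$ proves the first claim.

If $\sqrt n\abs{I_n}\le\ell+o_{P^n}(1)$, then $\abs I\le\ell$ almost surely at $h=0$. The Gaussian shifts are mutually absolutely continuous, so the same holds at every $h\in V$. This proves the second claim.

\emph{Step 2: the construction.}
Put $m=\lceil n^{3/4}\rceil$, $n'=n-m$ and $r_n=n^{-1/3}$. Compute $\hat\mu_m$ and $\hat\Sigma_m$ from the first $m$ observations, and round their entries to multiples of $1/n$. Call the results $\tilde\mu$ and $\tilde\Sigma$, replacing $\tilde\Sigma$ by the identity if it is not positive definite.

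For each of the countably many values of this pair, consider the experiment $N(\theta,\tilde\Sigma/n')$ with $\norm{\theta-\tilde\mu}\le r_n$. Choose an interval for $g(\theta)$ that has level $1-\alpha$ on this ball and whose criterion is within $1/n$ of the infimum. The criterion is worst-case expected length for $I_n^{\mathrm e}$ and fixed length for $I_n^{\mathrm f}$. Apply this interval to
\[
\hat\theta=\hat\mu_{n'}+\varepsilon_n\zeta/\sqrt{n'},\qquad \varepsilon_n=d_{n'}^{1/2},
\]
where $\hat\mu_{n'}$ uses the remaining observations and $\zeta\sim N(0,I_K)$ is independent of the data.

\emph{Step 3: uniform coverage.}
For any Borel set $E$, the function $x\mapsto P(x+\varepsilon_n\zeta\in E)$ is bounded by one and is $\varepsilon_n^{-1}$-Lipschitz. The law of $\sqrt{n'}\{\hat\theta-\mu(Q)\}$ is therefore within total variation $O(\varepsilon_n)$ of $N(0,\Sigma(Q)+\varepsilon_n^2I)$, uniformly in $Q$. By the eigenvalue bounds, the total variation distance from the law of $\hat\theta$ to $N(\mu(Q),\tilde\Sigma/n')$ tends to zero in probability, uniformly in $Q$. Since $\sqrt m\,r_n\to\infty$, the ball contains $\mu(Q)$ with probability tending to one uniformly. Conditioning on the pilot sample proves uniform validity.

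\emph{Step 4: length.}
Fix $P$ and put $\theta_0=\mu(P)$. Let $L(\Sigma)$ be the optimal criterion for the target $g'_{\theta_0}(u)$ in the experiment $N(u,\Sigma)$, $u\in\R^K$. For $\Sigma=\Sigma(P)$ this is the limit experiment on the span of the gradients of $\mu$. Thus $L(\Sigma(P))$ is at most the corresponding bound in Definition~\ref{def:bounds}. If $\tilde\Sigma\preceq(1+\delta)^2\Sigma(P)$, adding noise and using homogeneity gives $L(\tilde\Sigma)\le(1+\delta)L(\Sigma(P))$.

With probability tending to one, this matrix inequality holds and the pilot ball lies within $2r_n$ of $\theta_0$. This is true under $P^n$ and, by contiguity, under each $P^n_{n,h}$. On such a ball, $g(\theta)$ differs from $g(\theta_0)+g'_{\theta_0}(\theta-\theta_0)$ by $O(r_n^2)=o(n^{-1/2})$. Enlarging a nearly optimal interval for $g'_{\theta_0}$ by this amount shows that the chosen rule has criterion at most $n^{-1/2}\{(1+\delta)L(\Sigma(P))+o(1)\}$.

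As $\delta>0$ is arbitrary, the fixed-length claim follows. For expected length, apply the total variation bound of Step 3 to the bounded variable $\min(M,\sqrt n\abs{I_n^{\mathrm e}})$. This gives $\mathcal L_P(I_n^{\mathrm e})\le\Le(\gamma)$, and part (1) gives equality.
\end{proof}

\subsection{The modulus}

\begin{proof}[Proof of Theorem~\ref{thm:modulus}]
\emph{Step 1: a Lipschitz estimator.}
Fix $V$ and let $\omega=\omega_\gamma(t)<\infty$. The $(\omega/t)$-Lipschitz functions $T$ on $V$ with $T(0)=0$ form a convex set that is compact under locally uniform convergence. For each $h$, the quantity $b_T(h)=\gamma(h)-\E T(h+Z)$ is affine and continuous in $T$. For a finite $F\subset V$, the minimax theorem, Kantorovich--Rubinstein duality and \eqref{eq:mixing} give
\[
\min_T\max_{h,h'\in F}\{b_T(h)-b_T(h')\}
=\max_{\pi,\pi'\text{ on }F}\Bigl\{\int\gamma\,d(\pi-\pi')-\frac\omega tW(\pi,\pi')\Bigr\}\le\omega.
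\]
By compactness, a single $T$ has $\sup_Vb_T-\inf_Vb_T\le\omega$. Adding a constant to it gives the estimator in part (2).

\emph{Step 2: upper bounds.}
Take $t=t_\alpha$. Since $2\log(2/\alpha)\le3t_\alpha^2$, (G1) shows that $T\pm(1/2+\sqrt3)\omega$ is valid. Its length is less than $5\omega$. Taking $t=1$ instead gives mean squared error at most $5\omega^2/4$. The inequality $\Le\le\Lf$ is immediate.

\emph{Step 3: rescaling a valid interval.}
Let $I$ be valid on $V$, with $\sup_h\E_h\abs I\le\ell$ for some $0<\ell<\infty$. For $M\ge2$, define the randomized interval
\[
I_M(x)=M\cdot I\bigl(x/M+\sqrt{1-M^{-2}}\,Z'\bigr),
\]
where $Z'$ is a fresh standard Gaussian vector. Call a pair $(h,x)$ \emph{$M$-good} if, with $x$ held fixed,
\[
P\{\gamma(h)\notin I_M(x)\}\le\alpha^{2/3}\qquad\text{and}\qquad P\{\abs{I_M(x)}>64M\ell\}\le1/16.
\]

Write $x=h+z$. By homogeneity of $\gamma$, these probabilities are $U_{1/M}f_1(z)$ and $U_{1/M}f_2(z)$, where
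\[
f_1(y)=P\{\gamma(h/M)\notin I(h/M+y)\},\qquad f_2(y)=P\{\abs{I(h/M+y)}>64\ell\}.
\]
Both functions take values in $[0,1]$, with $\E f_1(Z)\le\alpha$ and $\E f_2(Z)\le1/64$. Suppose $0\le f\le1$ and $\E f(Z)\le\varepsilon\le1/4$. Applying (G2) with $p=5/4$ and $q=1+M^2/4$, and then Markov's inequality, gives
\[
P\{U_{1/M}f(Z)>\varepsilon^{2/3}\}\le\varepsilon^{(4/5-2/3)q}\le4^{-M^2/30}.
\]
Consequently, for every $h\in V$,
\begin{equation}\label{eq:good}
P\{(h,h+Z)\text{ is not $M$-good}\}\le2\cdot4^{-M^2/30}.
\end{equation}

\emph{Step 4: nearby good pairs have nearby targets.}
Put
\[
\eta=\frac{\sqrt3}2\inf_{0<\alpha\le1/4}\frac{z_{1-\alpha^{2/3}}}{t_\alpha}.
\]
This constant is positive, because the ratio is continuous and positive and has a positive limit as $\alpha\downarrow0$. Suppose that $(h,x)$ and $(h',x')$ are $M$-good and $\norm{x-x'}\le\eta Mt_\alpha$. The Gaussian inputs of $I_M(x)$ and $I_M(x')$ then differ by a standardized shift of at most $z_{1-\alpha^{2/3}}$. By (G5), $I_M(x)$ misses $\gamma(h')$ with probability at most $1/2$.

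Since $\alpha^{2/3}+1/2+1/16<1$, with positive probability $I_M(x)$ contains both targets and has length at most $64M\ell$. Hence
\begin{equation}\label{eq:near}
\abs{\gamma(h)-\gamma(h')}\le64M\ell.
\end{equation}

\emph{Step 5: integrating over scales.}
Let $\pi,\pi'$ be priors on $V$ with $W(\pi,\pi')\le t_\alpha$. Gluing along an optimal coupling gives random pairs $(h,x)$ and $(h',x')$ with $\E\norm{x-x'}\le t_\alpha$. In each pair, the first entry follows its prior and the second is the first plus independent standard Gaussian noise. By \eqref{eq:good} and \eqref{eq:near}, for all $M\ge2$,
\[
P\{\abs{\gamma(h)-\gamma(h')}>64M\ell\}\le4\cdot4^{-M^2/30}+P\{\norm{x-x'}>\eta Mt_\alpha\}.
\]
Integration in $M$ yields
\[
\E\abs{\gamma(h)-\gamma(h')}\le64\ell\Bigl(2+4\int_2^\infty4^{-M^2/30}\,dM+\eta^{-1}\Bigr)=C\ell.
\]
Thus $\omega_\gamma(t_\alpha)\le C\Le(\gamma)$. Finally, an estimator with root mean squared error at most $R$ gives an interval of level $3/4$ and length $4R$. Therefore $\omega_\gamma(1)\le\omega_\gamma(t_{1/4})\le4CR(\gamma)$.
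\end{proof}

\section{Maxima: the hidden maximizer and the lower bounds}\label{app:max}

The random tree below is a multilevel form of the soft-covering construction in information theory \citep{Wyner1975,Cuff2013}. Hypercontractivity lets us use far fewer nodes at each level than there are cells in the corresponding partition.

\begin{proof}[Proof of Lemma~\ref{lem:hide}]
\emph{Step 1: a random labelled tree.}
Take the partitions in (G4). Let $s\ge1$ be a universal integer chosen in Step 2, and put $\rho^2=2^{-s-2}$. Choose $d\ge1$ so that $\mathcal A_{d+s}$ consists of singletons. Let $a^*(g)$ be the smallest index maximizing $\ip{\lambda_a}g$, and put $p(A)=P\{a^*(Z)\in A\}$.

Form a rooted tree of depth $d$ with $m_0=1$ and
\[
m_j=100\cdot2^{2^j}\quad\text{nodes at level }j=1,\dots,d.
\]
Each node at level $j-1$ has $m_j/m_{j-1}$ children. Label the root by $[K]$. Given the labels through level $j-1$, label the nodes at level $j$ independently. A child of a node labelled $B$ receives the cell $A\in\mathcal A_{j+s}$, $A\subseteq B$, with probability $p(A)/p(B)$. The label of any node at level $j$ then has marginal law $p$ on $\mathcal A_{j+s}$. Cells of probability zero never occur and are omitted below.

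Let $S$ be the set of indices that label leaves. Choose a leaf uniformly at random. If its label is $\{a\}$, draw $G$ from the standard Gaussian law conditioned on $a^*(G)=a$. The chosen label has law $p$, so $G$ is standard Gaussian. Also $a^*(G)\in S$, which proves (a).

\emph{Step 2: the width of $S$.}
Fix the labels. For each node $v$, choose an index in its label and call the corresponding gradient $\lambda_v$. For a nonroot node, let $u_v$ be the unit vector in the direction of $\lambda_v-\lambda_{\mathrm{parent}(v)}$, or zero if this difference vanishes. Put
\[
\zeta=\max_{1\le j\le d}\ \max_{v\text{ at level }j}2^{-j/2}\ip{u_v}Z_+.
\]
A union bound gives $P(\zeta>x)\le\sum_{j\ge1}100\cdot2^{2^j}\exp(-2^{j-1}x^2)$. Hence $\E\zeta\le C_2$ for a universal constant that does not depend on $s$.

Along the path to a leaf labelled $\{a\}$, the first increment has norm at most $2\sigma$. For $j\ge2$, the increment at level $j$ has norm at most $\diam A_{j-1+s}(a)$. Summing the increments and using (G4),
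\[
w_0(S)\le C_2\max_a\Bigl\{3\sigma+\sum_{j\ge2}2^{j/2}\diam A_{j-1+s}(a)\Bigr\}
\le3C_2\sigma+2^{(1-s)/2}C_0C_2\,w_0.
\]
Choose $s$ so that $2^{(1-s)/2}C_0C_2\le1/2$. This proves (b).

\emph{Step 3: the likelihood ratio.}
Put $\tau=b/\sqrt{1+b^2}\le\rho$ and $Y=\tau G+\sqrt{1-\tau^2}\,G'$. This is a constant multiple of $bG+G'$ and is standard Gaussian. For a cell $A$, define
\[
f_A=\frac{U_\tau\ind\{a^*\in A\}}{p(A)}.
\]
Since $U_\tau$ is self-adjoint, $f_A$ is the density of $Y$ relative to $N$ when $G$ is drawn conditionally on $a^*(G)\in A$. Let $D_j$ be the average of $f_A$ over the labels of the $m_j$ nodes at level $j$. Then $D_0=1$, and $D_d$ is the conditional density of $Y$ given all the labels.

Given the labels through level $j-1$, a child of a node labelled $B$ has expected density $\sum_{A\subseteq B}p(A)f_A/p(B)=f_B$. Thus $D_j$ is a martingale in $L_2(N)$. Its $j$th increment is an average of $m_j$ conditionally independent, centered terms. It follows that
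\begin{equation}\label{eq:martingale}
\E\norm{D_d-1}^2_{L_2(N)}\le\sum_{j=1}^d\frac1{m_j}\sum_{A\in\mathcal A_{j+s}}p(A)\norm{f_A}^2_{L_2(N)}.
\end{equation}

By (G2) with exponents $1+\rho^2$ and $2$,
\[
\norm{f_A}^2_{L_2(N)}\le p(A)^{2/(1+\rho^2)-2}\le p(A)^{-2\rho^2}.
\]
By concavity, the inner sum in \eqref{eq:martingale} is therefore at most
\[
\sum_{A\in\mathcal A_{j+s}}p(A)^{1-2\rho^2}\le\abs{\mathcal A_{j+s}}^{2\rho^2}\le2^{2^{j-1}}.
\]
Hence \eqref{eq:martingale} is at most $100^{-1}\sum_{j\ge1}2^{-2^{j-1}}<1/100$. The density of $Y$ given $S$ is $\E[D_d\mid S]$, so Jensen's inequality proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
We may assume $\sigma>0$. Note that $\sqrt{2/\pi}\,\sigma\le w\le\sigma+2w_0$, where the second inequality follows from $\max_a\abs{\xi_a}\le\abs{\xi_1}+\max_{a,b}(\xi_a-\xi_b)$.

\emph{Step 1: upper bounds.}
In every case the plug-in maximum has error at most $\max_a\abs{\xi_a}$. By (G1), this variable has second moment at most $w^2+\sigma^2$, and it exceeds $w+\sqrt2\sigma t_\alpha$ with probability at most $\alpha$. In part (3), the interval $[-r,r]$ and the estimator zero are also available. This proves all the upper bounds.

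\emph{Step 2: part (1).}
Take $(S,G)$ from Lemma~\ref{lem:hide}, and let $\pi_S=\Law(\rho G\mid S)$ and $\pi=\Law(\rho G)$. By (G3), rescaled to variance $1+\rho^2\le2$, and by Lemma~\ref{lem:hide}(c), we have $\E W(\pi_S,\pi)\le1/5$. Parts (a) and (b) of the lemma and \eqref{eq:mixing} now give
\[
\rho\Bigl(\frac{w_0}2-C_1\sigma\Bigr)\le\E\int\gamma_S\,d(\pi_S-\pi)\le\frac65\max_S\omega_{\gamma_S}(1).
\]
A singleton $S$ gives $\max_S\omega_{\gamma_S}(t)\ge\sigma t$. Together these inequalities imply $\max_S\omega_{\gamma_S}(t)\ge c(w+\sigma t)$ for all $t\ge1$. Theorem~\ref{thm:modulus} completes the proof of (1).

\emph{Step 3: part (2).}
Fix a nonempty $S$. By affine independence, there are a vector $u$ and a number $\beta$ with $\ip{\lambda_a}u=\beta-\ind\{a\notin S\}$ for all $a$. As $B\to\infty$,
\[
\gamma_{[K]}(h+Bu)-B\beta=\max_a\bigl[\ip{\lambda_a}h-B\ind\{a\notin S\}\bigr]\longrightarrow\gamma_S(h),
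\]
with absolute value bounded by $\sigma\norm h$. Translating both priors by $Bu$ preserves $W$. Dominated convergence therefore gives $\omega_{\gamma_{[K]}}\ge\omega_{\gamma_S}$, and Step 2 applies.

\emph{Step 4: part (3), the variance term.}
Let $I$ be valid on the box, with worst-case expected length $\ell$. Choose $a$ with $\norm{\lambda_a}=\sigma$, and put $u=\min\{r/\sigma,z_{1-\alpha}\}$. The mean vector $(u\ip{\lambda_b}{\lambda_a}/\sigma)_{b\le K}$ lies in the box and has maximum $u\sigma$. It arises from a shift of norm $u$ in the underlying standard Gaussian vector.

At $\mu=0$, the interval therefore contains $u\sigma$ with probability at least $1/2$, by (G5). It contains zero with probability at least $3/4$. Hence
\[
\ell\ge u\sigma/4\ge c\min\{r,\sigma t_\alpha\}.
\]
It remains to prove $\ell\ge c\min\{r,w\}$ when $w/\sigma$ exceeds a sufficiently large universal constant.

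\emph{Step 5: part (3), the width term.}
Put $B=100w$ and $b=\min\{\rho,r/(3B)\}$, and define
\[
\mu_a=b\bigl[\ip{\lambda_a}G-2B\ind\{a\notin S\}\bigr].
\]
Under the first prior, $(S,G)$ has the law in Lemma~\ref{lem:hide}. Under the second, it has the same marginals but independent components. Writing $\xi_a=\ip{\lambda_a}{G'}$ shows that $X$ is a function of $(S,bG+G')$. By Lemma~\ref{lem:hide}(c), its two laws are within total variation $1/20$.

Under either prior, $\max_a\abs{\ip{\lambda_a}G}\le B$ with probability at least $0.99$. On this event $\mu$ is in the box and $\max_a\mu_a=b\gamma_S(G)$. Put
\[
u_1=b(w_0-10\sigma),\qquad u_0=b(w_0/2+C_1\sigma+10\sigma).
\]
By Lemma~\ref{lem:hide}(a), (G1) and Chebyshev's inequality, the first prior gives probability at least $0.98$ to points of the box with maximum at least $u_1$. By Lemma~\ref{lem:hide}(b) and the same inequalities applied conditionally on $S$, the second gives probability at least $0.98$ to points of the box with maximum at most $u_0$.

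The upper endpoint of $I$ is thus at least $u_1$ with probability at least $0.73$ under the first mixture, and hence at least $0.68$ under the second. Under the second, with probability at least $0.73$, the mean is in the box and the lower endpoint is at most $u_0$. These events intersect with probability at least $0.41$, so
\[
\ell\ge0.41(u_1-u_0)\ge cbw\ge c'\min\{r,w\}.
\]
Finally, the risk bound follows by applying the length bound with $\alpha=1/4$ to the Chebyshev interval around an estimator.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Let $X_i'$ be an independent second sample and let $g_i$ be independent standard normal variables. Symmetrization gives
\[
\E\sup_f\abs{\mathbb P_nf-Qf}\le\sqrt{\pi/2}\ \E\sup_f\Bigl|n^{-1}\sum_ig_i\{f(X_i)-f(X_i')\}\Bigr|.
\]
Let $\hat Q$ be the empirical law of all $2n$ points. Conditionally on these points, the covariance of the last process is dominated by $4/n$ times that of $\mathbb G_{\hat Q}$. The right side is therefore at most $\sqrt{2\pi}\,w^*/\sqrt n$. Two-point laws show that every $f\in\mathcal F$ has oscillation at most $\sqrt{2\pi}\,w^*$. The bounded-differences inequality now gives the coverage claim.

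For the converse, choose $P$ and a finite subclass whose gradients $f-Pf$ have $w>u$. Theorem~\ref{thm:max}(1) supplies a subset $S$ with $\Le(\gamma_S)\ge cu$. Put $\kappa_f=Pf+\ind\{f\notin S\}$ for all $f\in\mathcal F$. In a total variation neighborhood of $P$, we have $\Psi_\kappa(Q)=\max_{f\in S}(Qf-Pf)$. Expectations of bounded functions are differentiable along every DQM path, so the derivative is $\gamma_S$. Apply Theorem~\ref{thm:transfer}(1).
\end{proof}

\section{Conditional maxima: the modulus and attainment}\label{app:cm}

We use the Fourier transform $\hat f(u)=\int e^{-\ii\ip ux}f(x)\,dx$. The next lemma is a Fourier form of the approximation and moment-matching arguments of \citet{LNS1999} and \citet{CaiLow2011}.

\begin{lemma}[a single stratum]\label{lem:stratum}
\begin{enumerate}[label=(\alph*)]
\item There is a universal $c_0>0$ such that, for each $\Lambda\ge1$, some symmetric priors $\nu,\nu'$ on $\R$ satisfy $\int\abs x\,d(\nu-\nu')=c_0/\Lambda$ and $W(\nu,\nu')\le Ce^{-\Lambda^2/4}$.
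\item Let $\varphi$ be $a$-Lipschitz on $\R^d$, and let $\Lambda\ge1/2$. There is a function $\psi$ with Lipschitz constant at most $C_dae^{\Lambda^2}$ such that $\sup_x\abs{\E\psi(x+Z)-\varphi(x)}\le C_da/\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix a real, even Schwartz function $f\ne0$ whose transform is nonnegative and supported in $\{1\le\abs u\le2\}$. Then $\int f=0$, and we normalize $f$ so that $f_+$ and $f_-$ are probability densities. The identity
\begin{equation}\label{eq:abs}
\abs x=\frac2\pi\int_0^\infty\frac{1-\cos ux}{u^2}\,du
\end{equation}
gives $\int\abs xf(x)\,dx=-(2/\pi)\int_0^\infty\hat f(u)u^{-2}\,du=:-c_0<0$. Let $\nu$ and $\nu'$ have densities $\Lambda f_-(\Lambda x)$ and $\Lambda f_+(\Lambda x)$.

The distance $W(\nu,\nu')$ equals $\norm F_1$, where $F$ is the difference of the distribution functions of the two Gaussian mixtures. This is a Schwartz function with $\hat F(u)=-\hat f(u/\Lambda)e^{-u^2/2}/(\ii u)$, supported in $\{\Lambda\le\abs u\le2\Lambda\}$. The Cauchy--Schwarz inequality and Plancherel's identity give $\norm F_1\le C(\norm{\hat F}_2+\norm{\hat F'}_2)\le Ce^{-\Lambda^2/4}$.

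(b) Fix a smooth, real, even function $\chi$ supported in the unit ball, with $\chi(0)=1$. Define $k_\Lambda$ by $\hat k_\Lambda(u)=\chi(u/\Lambda)e^{\norm u^2/2}$, and put $\psi=\varphi*k_\Lambda$. Bounding $\norm{k_\Lambda}_1$ by the $L_2$ norms of the derivatives of $\hat k_\Lambda$ through order $d$ gives $\norm{k_\Lambda}_1\le C_de^{\Lambda^2}$. This proves the Lipschitz bound.

The function $x\mapsto\E\psi(x+Z)$ is the convolution of $\varphi$ with the kernel whose transform is $\chi(u/\Lambda)$. That kernel has integral one and absolute first moment $C_d/\Lambda$, which proves the bias bound.
\end{proof}

We also use an elementary inequality. If $a_1\ge a_2\ge\cdots\ge0$ and $H=\sum_ka_k/\sqrt{\log(ek)}$, then $H\ge ka_k/\sqrt{\log(ek)}$ for each $k$. Consequently
\begin{equation}\label{eq:series}
\sum_ka_k^2\sqrt{ek}\le H^2\sum_k\frac{\sqrt{ek}\,\log(ek)}{k^2}\le CH^2.
\end{equation}

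\begin{proof}[Proof of Theorem~\ref{thm:cm}]
\emph{Step 1: a lower bound from disjoint sets.}
Let $B_1,\dots,B_m$ be disjoint sets with $\bar a_k^2:=\int_{B_k}v\,dP_X>0$. Measurably choose active indices $j(x),j'(x)$ attaining $v(x)$, and put
\[
e_k=\ind\{X\in B_k\}\,(r_{j(X)}-r_{j'(X)})/\bar a_k.
\]
These are orthonormal scores. Since the sets are disjoint, \eqref{eq:cm} gives $\gamma(\sum_kx_ke_k)=\sum_k\gamma(x_ke_k)$. It also gives
\[
\gamma(e_k)+\gamma(-e_k)\ge\E[(r_{j(X)}-r_{j'(X)})e_k]=\bar a_k.
\]

Apply Lemma~\ref{lem:stratum}(a) with $\Lambda_k^2=C\log(ek)$, where $C$ is large enough that $W(\nu_k,\nu_k')\le1/(2k^2)$. Coupling the coordinates separately shows that the two product priors on $\spn(e_k)$ are at distance $W\le1$. For a symmetric law $\nu$, we have $\int\gamma(xe_k)\,d\nu=\frac12\{\gamma(e_k)+\gamma(-e_k)\}\int\abs x\,d\nu$. Hence
\begin{equation}\label{eq:sets}
\omega_\gamma(1)\ge c\sum_{k\le m}\frac{\bar a_k}{\sqrt{\log(ek)}}.
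\end{equation}

If $v\,dP_X$ has a nonatomic part of mass $\delta>0$, divide that part into $m$ sets of equal mass. The right side of \eqref{eq:sets} is then at least $c\sqrt{\delta m/\log(em)}$, which tends to infinity. Theorem~\ref{thm:modulus} gives part (1).

In the atomic case, take the $m$ largest atoms and let $m$ increase. Moreover, $\gamma\ge\ip{\lambda_0}\cdot$, so point masses give $\omega_\gamma(1)\ge\norm{\lambda_0}$. This proves the lower bound in part (2).

\emph{Step 2: the upper bound.}
Let $x_k$ be the atom of mass $a_k^2$, and suppose that $H=\sum_ka_k/\sqrt{\log(ek)}$ is finite. Let $V_k$ be the span of the functions $\ind\{X=x_k\}(r_j-r_{j_0(x_k)})$, $j\in\mathcal J^*(x_k)$. These spaces are orthogonal and have dimension less than $J$. Each spanning function has norm at most $a_k$. Thus
\[
\gamma(h)=\ip{\lambda_0}h+\sum_k\varphi_k(h),
\]
where $\varphi_k$ is an $a_k$-Lipschitz function of the projection of $h$ on $V_k$. The partial sums are bounded by $(\sum_ka_k^2)^{1/2}\norm h$.

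Apply Lemma~\ref{lem:stratum}(b) to $\varphi_k$ with $\Lambda_k^2=\frac14\log(ek)$. By orthogonality and \eqref{eq:series}, the estimator $\sum_{k\le m}\psi_k$ has Lipschitz constant at most
\[
C_J\Bigl(\sum_ka_k^2\sqrt{ek}\Bigr)^{1/2}\le C_JH.
\]
Its bias for $\sum_{k\le m}\varphi_k$ is also at most $C_JH$.

Let $W(\pi,\pi')\le1$, and enlarge the space carrying the priors to contain $V_1,\dots,V_m$. The two bounds imply $\int\sum_{k\le m}\varphi_k\,d(\pi-\pi')\le C_JH$. Let $m$ increase and use dominated convergence. The linear term contributes at most $\norm{\lambda_0}$. This proves the bound on $\omega_\gamma(1)$. The remaining claims follow from Theorem~\ref{thm:modulus} and $\omega_\gamma(1)\le\omega_\gamma(t_\alpha)\le t_\alpha\omega_\gamma(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trial}]
\emph{Step 1: the lower bound.}
Let $P$ be the law under which $Y$ is a fair sign independent of $(X,A)$. Both treatments are optimal everywhere. By \citet[Sections 6.1--6.2]{Xu2026}, \eqref{eq:cm} holds along every DQM path, with $r_a=2\ind\{A=a\}Y$ and hence $v\equiv4$.

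The scores $e_k$ in Step 1 of the preceding proof are bounded and have conditional mean zero given $(X,A)$. For $h$ in their span, the paths $(1+th)P$ therefore stay in the trial model. Assumption~\ref{ass:paths} holds with this span as $\T$, and \eqref{eq:sets} holds with $\bar a_k=2\sqrt{P_X(B_k)}$.

Apply Theorems~\ref{thm:transfer}(1) and~\ref{thm:modulus} to nearly optimal intervals, along a subsequence attaining $\liminf_n\sqrt n\,\ell_n$. Taking the supremum over the sets $B_k$ gives the lower bound, including the case $H(P_X)=\infty$.

\emph{Step 2: the bias of \eqref{eq:estimator}.}
Suppose that $H=H(P_X)$ is finite. For the analysis, extend the sample to an infinite sequence, so that $\hat\Psi$ is defined for all values of $n_0$. Put
\[
\theta_k=\E[D\ind\{X=x_k\}],\qquad s_k^2=m^{-1}\E[D^2\ind\{X=x_k\}]\le4p_k/m.
\]
Then $\Psi=\E Y+\frac12\sum_k\abs{\theta_k}$. The first $n_0$ observations form a Poisson process. The $T_k$ are therefore independent, and the Poisson product formula gives, for real $u,u'$,
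\begin{equation}\label{eq:poisson}
\E\Pi_k(u)=e^{\ii u\theta_k},\qquad
\E\Pi_k(u)\Pi_k(u')=e^{\ii(u+u')\theta_k-uu's_k^2}.
\end{equation}

On $[0,\Lambda_k]$, the integrand in \eqref{eq:estimator} is bounded by an exponential function of $n_0$, so Fubini's theorem applies to its first two moments. In particular,
\[
\E T_k=f_k(\theta_k),\qquad f_k(\theta):=\frac2\pi\int_0^{\Lambda_k}\frac{1-\cos u\theta}{u^2}\,du.
\]
By \eqref{eq:abs}, $0\le\abs\theta-f_k(\theta)\le4/(\pi\Lambda_k)$. The total bias is thus at most $CH/\sqrt n$.

\emph{Step 3: the variance.}
Since $\re\Pi_k(u)=\{\Pi_k(u)+\Pi_k(-u)\}/2$, expanding the exponential in \eqref{eq:poisson} gives
\[
\Cov\{\re\Pi_k(u),\re\Pi_k(u')\}
=\sum_{d\ge1}\frac{s_k^{2d}}{d!}\,\partial_\theta^d\cos(u\theta)\,\partial_\theta^d\cos(u'\theta)\Big|_{\theta=\theta_k}.
\]
On $[0,\Lambda_k]$, the quantity $u^{-2}\abs{\partial_\theta^d\cos(u\theta)}$ is at most $\abs\theta$ for $d=1$ and at most $\Lambda_k^{d-2}$ for $d\ge2$. We may therefore integrate term by term. Moreover $\abs{f_k^{(d)}}\le2\Lambda_k^{d-1}$ for all $d\ge1$, where the case $d=1$ uses $\abs{\int_0^xy^{-1}\sin y\,dy}\le2$. Hence
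\[
\Var T_k=\sum_{d\ge1}\frac{s_k^{2d}}{d!}f_k^{(d)}(\theta_k)^2\le4s_k^2e^{s_k^2\Lambda_k^2}\le\frac{16p_k\sqrt{ek}}m.
\]
By \eqref{eq:series} with $a_k=\sqrt{p_k}$, these variances sum to at most $CH^2/n$. The same inequality shows that $H\ge c$, because $\sum_kp_k=1$. It follows that $\E(\hat\Psi-\Psi)^2\le CH^2/n$.

\emph{Step 4: the interval.}
By Chebyshev's inequality, $\hat\Psi\pm CH/\sqrt{n\alpha}$ has coverage at least $1-\alpha$ at every law. Reporting $[-1,1]$ when $n_0>n$ cannot reduce coverage. It adds at most $2P(n_0>n)\le4/n$ to the expected length, which proves the upper bound.
\end{proof}

\end{document}
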